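\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\saw}[1]{(\!(#1)\!)}

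\title{Newton Polygons of Curves with Bounded Denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article concerns the question of which Newton polygons and Ekedahl--Oort types occur for smooth curves in characteristic $p$. Fix a prime $p$ and an integer $h$. We prove that there is an $\varepsilon>0$ such that every symmetric Newton polygon of height $2g$, with slopes of denominator at most $h$ and $p$-rank at least $(1-\varepsilon)g$, occurs for a smooth curve of genus $g$. This is a positive proportion of all polygons with such slopes, and almost all of the corresponding strata have codimension greater than $\dim\calM_g$. The same holds for Ekedahl--Oort types with indecomposable factors of bounded order, where we show that a linear lower bound on the $p$-rank is also necessary. In particular, for bounded denominators, Oort's conjecture on sums of Newton polygons holds after adding linearly many ordinary slopes.
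\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $Y$ be a curve of genus $g$ over $k$, with Jacobian $J(Y)$. Curves are smooth, projective and connected unless we say otherwise. The isogeny class of $J(Y)[p^\infty]$ is recorded by a symmetric Newton polygon of height $2g$, and the isomorphism class of $J(Y)[p]$ is called the Ekedahl--Oort type. Either invariant determines the $p$-rank $f$. Which Newton polygons and which Ekedahl--Oort types come from curves?

Every $p$-rank occurs, by Faber and van der Geer \cite{FvdG}. For the finer invariants, most strata in $\calA_g$ have codimension far greater than $\dim\calM_g=3g-3$, so a dimension count gives no reason for them to contain a Jacobian. Nevertheless, Oort conjectured that if two Newton polygons occur for curves, then so does their sum $\xi_1\oplus\xi_2$, obtained by taking the union of the slopes \cite[Conjecture 8.5.7]{Oort05}. Accordingly, polygons whose slopes have small denominators are expected to be the easiest to realize \cite[\S5.3]{PriesSurvey}.

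The evidence so far is of two kinds. First, certain polygons of small codimension occur in every large genus (see \cite{PriesSurvey,PriesOort}). Second, curves with automorphisms give special sequences of polygons of large codimension. Among these are the supersingular curves of van der Geer and van der Vlugt \cite{vdGvdV}, the $\Z/p\Z$-covers of Booher--Pries \cite{BP} and Kramer-Miller \cite{KM}, and the cyclic covers of $\PP^1$ studied by Li--Mantovan--Pries--Tang \cite{LMPT} and Blache \cite{Blache}. In these constructions one chooses the cover and then computes the polygon. Similarly, Pries and Ulmer \cite{PU} show that every $\mathrm{BT}_1$ group scheme is a direct factor of some $J(Y)[p]$, but the complementary factor cannot be chosen.

In this article we prescribe the invariant in advance. Once the denominators are bounded, we show that the multiplicities of the slopes in $(0,\frac12]$ may be chosen freely and independently, up to a constant times $g$. There is no congruence condition on $p$ or $g$, and no condition on the multiplicities beyond those satisfied by all abelian varieties.

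\subsection{Main results}

We say that a Newton polygon or an Ekedahl--Oort type \emph{occurs} if it is that of a curve over $k$. We write $\ord$ for either invariant of an ordinary elliptic curve. Throughout, $h\geq 2$ is an integer and $p$ is any prime.

\begin{theorem}\label{t:NP}
There is an $\varepsilon=\varepsilon(p,h)>0$ with the following property. Let $\xi$ be a symmetric Newton polygon of height $2g$ whose slopes have denominator at most $h$. If $\xi$ has $p$-rank $f\geq(1-\varepsilon)g$, then $\xi$ occurs. Moreover, the curves with Newton polygon $\xi$ form a locus of dimension at least $\varepsilon g$ in $\calM_g$.
\end{theorem}

For Ekedahl--Oort types we obtain the same statement, together with a converse.

\begin{theorem}\label{t:EO}
There is an $\varepsilon=\varepsilon(p,h)>0$ with the following property. Let $G$ be an Ekedahl--Oort type of dimension $g$ and $p$-rank $f$ whose indecomposable factors have order at most $p^h$.
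\begin{enumerate}
\item If $f\geq(1-\varepsilon)g$, then $G$ occurs, on a locus of dimension at least $\varepsilon g$.
\item If $f+1\leq p^{-2h}g$, then $G$ does not occur.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (2) is elementary, and is in the spirit of the genus bounds of Ekedahl \cite{Ekedahl} and Re \cite{Re}. Re treats the rank of the Cartier operator itself, and the case in which one of its powers vanishes.
\end{remark}

Our constants are effective but small, and we do not know the best ones. For the slope $\frac12$ we can be more precise.

\begin{theorem}\label{t:half}
Let $p$ be odd and let $E$ be a supersingular elliptic curve. There is a constant $c_p$ such that, for all integers $g$ and $s$ with
\[
0\leq s\leq\frac{p-1}{2p}\,g-c_p,
\]
some curve of genus $g$ has Ekedahl--Oort type $E[p]^s\times\ord^{g-s}$. Its Newton polygon has the slope $\frac12$ with multiplicity $2s$, and its other slopes are $0$ and $1$.
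\end{theorem}

\begin{remark}
Kramer-Miller \cite{KM} realized these polygons for multiples $s$ of $p-1$ up to about $g/3$. For $p\equiv2\bmod 3$, it is shown in \cite{LMPT} that in each genus one of them occurs with $s\geq\lfloor g/3\rfloor$.
\end{remark}

\subsection{Outline of proof}

Our curves are cyclic covers $Y\to X$ of degree $m$ prime to $p$. Almost all of the non-ordinary part of $J(Y)$ is forced by the local monodromy. A bounded remainder is carried by $X$.

\paragraph{Signatures}
The dimensions of the eigenspaces of $H^0(Y,\Omega^1)$ are sums of local terms, one for each branch point. Whenever these dimensions vary along a Frobenius orbit of characters, they force slopes other than $0$ and $1$. The nonvanishing of $L(1,\chi)$ shows that the local terms span all odd functions on $\Z/m\Z$. Thus we can place the desired slopes on chosen orbits and force nothing on the others. The price is that all multiplicities must be divisible by a fixed integer $N$.

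\paragraph{Covers of a Fixed Curve}
We then need a cover with no non-ordinary part beyond that of $X$ and the forced one. Such a cover is called $\mu$-ordinary. For $X=\PP^1$ their existence is a theorem of Blache \cite{Blache}, following Bouw \cite{Bouw} and Lin--Mantovan--Singal \cite{LMS}. Our base curve is special and of positive genus, so in \S\ref{s:fixed} we give a different argument. The Gauss--Manin connection turns a failure of $\mu$-ordinarity into a quadratic differential on $X$ with too many zeros.

\paragraph{The Base Curve}
It remains to correct the multiplicities modulo $N$ and the genus modulo $m-1$. Finitely many base curves suffice for this. In \S\ref{s:base} we obtain them by smoothing a configuration of supersingular elliptic curves in which any two components meet.

\subsection{Applications}

\subsubsection{Oort's Conjecture}
Let $\xi_1$ and $\xi_2$ be symmetric Newton polygons of heights $2g_1$ and $2g_2$, with denominators at most $h$. Theorem \ref{t:NP} shows that $\xi_1\oplus\xi_2\oplus\ord^n$ occurs for every $n\geq(g_1+g_2)/\varepsilon$. One of the summands may even have arbitrary denominators: if $\xi_1$ is the polygon of any curve, then by Theorem \ref{t:main} the polygon $\xi_1\oplus\xi_2^N\oplus\ord^n$ occurs for some $n=O_{p,h}(g_1+g_2)$, where $N$ depends only on $p$ and $h$.

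We do not prove Oort's conjecture itself, which allows no added ordinary slopes. For Ekedahl--Oort types, however, linear growth is the truth. If $G\neq0$ is a type of $p$-rank zero, then by Theorem \ref{t:EO} the least $n$ for which $G^d\times\ord^n$ occurs has order of magnitude exactly $d$ as $d\to\infty$.

\subsubsection{Unlikely Intersections}
Let $d$ be the number of fractions in $(0,\frac12]$ with denominator at most $h$. The symmetric polygons of height $2g$ with denominators at most $h$ correspond to the lattice points in the $g$-th dilate of a $d$-dimensional simplex. The proportion of them covered by Theorem \ref{t:NP} therefore tends to $\varepsilon^d>0$. On the other hand, by Oort's dimension formula \cite{OortNP}, such a polygon of $p$-rank $g-s$ has codimension at least $s^2/2h$ in $\calA_g$. This exceeds $3g-3$ once $s\geq\sqrt{6hg}$. So almost all of the polygons in Theorem \ref{t:NP} give unlikely intersections with the Torelli locus.

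\section{Graded Dieudonn\'e Modules}\label{s:modules}

This section collects the semilinear algebra that we need. We use contravariant Dieudonn\'e modules over the Witt ring $W$ of an algebraically closed field, with Frobenius $\sigma$.

\subsection{Words}

\begin{definition}
A \emph{word} of length $\ell=\ell(w)$ is a function $w:\Z/\ell\Z\to\{0,1\}$, taken up to rotation. Its \emph{complement} is $w^c=1-w$, and we put $|w|=\sum_i w_i$. A word is \emph{primitive} if it is not a repetition of a shorter one. We let $M(w)$ be the Dieudonn\'e module with basis $(e_i)_{i\in\Z/\ell\Z}$ and
\[
Fe_i=p^{w_i}e_{i+1},
\]
and we let $\calG(w)$ be the corresponding $p$-divisible group.
\end{definition}

The group $\calG(w)$ has height $\ell$, is isoclinic of slope $|w|/\ell$, and has dual $\calG(w^c)$. It is local-local exactly when $w$ is not constant.

\begin{lemma}\label{l:word}
Let $M=\bigoplus_{i\in\Z/\ell\Z}M_i$ be a Dieudonn\'e module in which each $M_i$ is free of rank $n$ and $FM_i=p^{w_i}M_{i+1}$. Then $M\cong M(w)^n$. In particular, the $n$-fold repetition of $w$ has module $M(w)^n$.
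\end{lemma}
\begin{proof}
The operator $p^{-|w|}F^\ell$ is a $\sigma^\ell$-linear bijection of $M_0$, so it fixes a basis. For each vector $e$ of this basis, the vectors $p^{-(w_0+\dots+w_{i-1})}F^ie$ span a copy of $M(w)$, and $M$ is the direct sum of these copies.
\end{proof}

Let $\calW_h$ be the finite set of non-constant primitive words of length at most $h$. We call $\nu:\calW_h\to\Z_{\geq0}$ \emph{symmetric} if $\nu(w)=\nu(w^c)$ for all $w$, and we then put
\[
\calG(\nu)=\prod_w\calG(w)^{\nu(w)},\qquad s(\nu)=\frac12\sum_w\nu(w)\ell(w).
\]
By Kraft's classification, the indecomposable $\mathrm{BT}_1$ group schemes are the $\calG(w)[p]$ with $w$ primitive, and every $\mathrm{BT}_1$ is uniquely a product of these. By Oort \cite{OortEO}, the Ekedahl--Oort types are exactly the self-dual $\mathrm{BT}_1$ group schemes; see also \cite[\S\S2--3]{PU}. Thus the types in Theorem \ref{t:EO} are the
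\[
\calG(\nu)[p]\times\ord^f,\qquad \nu\text{ symmetric},\quad g=f+s(\nu).
\]
Likewise, the non-ordinary part of a polygon in Theorem \ref{t:NP} is the polygon of some $\calG(\nu)$ with $\nu$ symmetric. For a slope $a/b$ in lowest terms, one uses the word with $a$ ones followed by $b-a$ zeros.

\subsection{\texorpdfstring{$\mu$}{Mu}-Ordinary Modules}

By a \emph{graded module} we mean a Dieudonn\'e module $M=\bigoplus_{i\in\Z/\ell\Z}M_i$ with $FM_i\subseteq M_{i+1}$, each $M_i$ being free of the same rank $n$. We put
\[
\Fil_i=\ker(F\mid M_i/pM_i)=VM_{i+1}/pM_i,\qquad\ff_i=\dim\Fil_i,
\]
and call $(\ff_i)$ the \emph{signature}. For $1\leq j\leq n$, let $w^{(j)}$ be the word with $w^{(j)}_i=1$ exactly when $\ff_i\geq j$.

\begin{definition}
We say that $M$ is \emph{$\mu$-ordinary} if $M\cong\bigoplus_{j=1}^nM(w^{(j)})$ as a Dieudonn\'e module.
\end{definition}

For $0\leq d\leq n$ let
\[
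c_i(d)=\max(0,d+\ff_i-n)=\sum_{j>n-d}w^{(j)}_i.
\]
The map $F:M_i\to M_{i+1}$ has $n-\ff_i$ elementary divisors equal to $1$ and $\ff_i$ equal to $p$. Hence $\Phi_{i,d}=p^{-c_i(d)}\wedge^dF$ maps $\wedge^dM_i$ into $\wedge^dM_{i+1}$. Let $\Phi_d=\Phi_{\ell-1,d}\circ\dots\circ\Phi_{0,d}$. If $\lambda_1\leq\dots\leq\lambda_n$ are the slopes of $F^\ell$ on $M_0$, then
\begin{equation}\label{eq:bound}
\lambda_1+\dots+\lambda_d\geq\sum_ic_i(d),
\end{equation}
with equality if and only if $\Phi_d$ is not nilpotent modulo $p$.

The next lemma is due to Moonen \cite[Theorem 1.3.7]{Moonen}. We include a proof, which follows Katz's Newton--Hodge decomposition \cite{Katz}.

\begin{lemma}\label{l:mu}
A graded module is $\mu$-ordinary if and only if \eqref{eq:bound} is an equality for every $d$.
\end{lemma}
\begin{proof}
Equality for every $d$ means that $\lambda_d=|w^{(n-d+1)}|$ for $1\leq d\leq n$. This clearly holds if $M$ is $\mu$-ordinary.

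Conversely, assume equality, and suppose that $\lambda_d<\lambda_{d+1}$. Let $P_i$ and $Q_i$ be the saturated submodules of $M_i$ on which $F^\ell$ has slopes $\leq\lambda_d$ and $>\lambda_d$. The slope zero part of $\Phi_d$ is $\wedge^dP_0$, and its positive slope part is the kernel of $\wedge^dM_0\to\wedge^d(M_0/Q_0)$. By Fitting's lemma, $\wedge^dM_0$ is the direct sum of these two. Thus $P_0\to M_0/Q_0$ has unit determinant, and $M_0=P_0\oplus Q_0$. In the same way $M_i=P_i\oplus Q_i$ for all $i$. The determinant of $F:P_i\to P_{i+1}$ has valuation at least $c_i(d)$. Summing over $i$ and using equality in \eqref{eq:bound}, we see that its valuation is exactly $c_i(d)$.

It follows that $M$ is the direct sum of its isoclinic parts. Consider the part $M'$ belonging to a maximal run $\lambda_{d+1}=\dots=\lambda_{d'}$. The words $w^{(j)}$ with $n-d'<j\leq n-d$ decrease with $j$ and have the same number of ones, so they all equal a single word $w$. The determinant of $F:M'_i\to M'_{i+1}$ then has valuation $c_i(d')-c_i(d)=(d'-d)w_i$. As the elementary divisors are $1$ or $p$, we get $FM'_i=p^{w_i}M'_{i+1}$. Now apply Lemma \ref{l:word}.
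\end{proof}

\begin{remark}\label{r:open}
Thus $M$ is $\mu$-ordinary exactly when its Newton polygon is the lowest one allowed by its rank and signature. By the specialization theorem \cite[Theorem 2.3.1]{Katz}, this is an open condition in families. Note also that a graded module with only the slopes $0$ and $1$ has constant signature. Its direct sum with a $\mu$-ordinary module is therefore $\mu$-ordinary.
\end{remark}

\subsection{Transverse Subspaces}

We say that a subspace $U\subseteq M_i/pM_i$ is \emph{transverse} if $U\cap\Fil_i=0$ or $U+\Fil_i=M_i/pM_i$. In that case we define a subspace of $M_{i+1}/pM_{i+1}$ by
\[
U^+=\begin{cases}F(U)&\text{if }U\cap\Fil_i=0,\\ V^{-1}(U)&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{l:plus}
If $U$ is transverse of dimension $d$, then $\dim U^+=d$, and the reduction of $\Phi_{i,d}$ maps $\wedge^dU$ onto $\wedge^dU^+$.
\end{lemma}
\begin{proof}
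This is clear if $U\cap\Fil_i=0$, since then $c_i(d)=0$. Otherwise put $c=c_i(d)=\dim(U\cap\Fil_i)$. Lift a basis of $U$ to vectors $u_1,\dots,u_{d-c},Vv_1,\dots,Vv_c$ of $M_i$, where the $u_j$ span a complement of $\Fil_i$ modulo $p$. Then $\Phi_{i,d}$ sends their wedge product to
\[
Fu_1\wedge\dots\wedge Fu_{d-c}\wedge v_1\wedge\dots\wedge v_c.
\]
Modulo $p$, the $Fu_j$ form a basis of $\operatorname{im}F=\ker V$, and the $v_j$ complete it to a basis of $V^{-1}(U)$.
\end{proof}

\section{Cyclic Covers}\label{s:covers}

Fix an integer $m\geq3$ prime to $p$ and a curve $X$ of genus $g_0$. For any curve $Y$, we write $\calL(Y)$ for the local-local part of $J(Y)[p^\infty]$. We let $\langle x\rangle$ be the fractional part of $x$, and we put $\saw{x}=\langle x\rangle-\frac12$ for $x\notin\Z$ and $\saw{x}=0$ for $x\in\Z$.

\subsection{Definitions}\label{ss:defs}

Let $\ba=(a_1,\dots,a_r)$ be a tuple of nonzero residues modulo $m$, represented by integers $0<a_j<m$. We define its \emph{weight} and its \emph{bias} by
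\[
\gamma(\ba)=\frac12\sum_j\bigl(m-\gcd(a_j,m)\bigr),\qquad\beta_\ba(t)=\sum_j\saw{ta_j/m}\quad(t\in\Z/m\Z).
\]
Both are additive under concatenation of tuples. We call $\ba$ an \emph{inertia type} if $m\mid\sum a_j$ and some $a_j$ is prime to $m$.

A \emph{cover of type $\ba$} is a cyclic cover $Y\to X$ obtained by adjoining an $m$-th root $y$ of a function with divisor $\sum a_jP_j-mD$. Here $P_1,\dots,P_r$ are distinct points and $D$ is a divisor. The curve $Y$ is connected, of genus
\begin{equation}\label{eq:genus}
g=m(g_0-1)+1+\gamma(\ba).
\end{equation}
These covers are parametrized by the scheme $\calH(X,\ba)$ of tuples $(P_1,\dots,P_r,[D])$ with $mD\sim\sum a_jP_j$. It is finite \'etale and surjective over the space of $r$ distinct points of $X$, and locally it carries a family of covers.

The Dieudonn\'e module $M=H^1_{\mathrm{crys}}(Y)$ of $J(Y)[p^\infty]$ reduces modulo $p$ to $H^1_{\mathrm{dR}}(Y)$, where the kernel of $F$ is $H^0(Y,\Omega^1)$ \cite{Oda}. We decompose $M=\bigoplus_{t\in\Z/m\Z}M_t$ under the Galois group, so that $M_t$ has the character of $y^{-t}$. Then $FM_t\subseteq M_{pt}$ and $M_0=H^1_{\mathrm{crys}}(X)$. Each orbit of multiplication by $p$ on $\Z/m\Z$ gives a graded module.

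\begin{definition}
The cover $Y\to X$ is \emph{$\mu$-ordinary} if the graded module of every nonzero orbit is $\mu$-ordinary.
\end{definition}

By Remark \ref{r:open}, such covers form an open subset of $\calH(X,\ba)$. Let us compute the signatures. For a rational differential $\alpha$ on $X$, the form $y^{-t}\alpha$ is regular on $Y$ if and only if $\alpha$ is a section of $\Omega^1_X(tD-\sum\lfloor ta_j/m\rfloor P_j)$. For $t\neq0$, Riemann--Roch gives
\begin{equation}\label{eq:sig}
\ff_t=g_0-1+\sum_j\langle ta_j/m\rangle=\frac{n_t}{2}+\beta_\ba(t).
\end{equation}
Here $n_t=2g_0-2+\#\{j:m\nmid ta_j\}$ is the rank of $M_t$, which is constant on orbits. For a $\mu$-ordinary cover, the non-constant words are therefore determined by the bias. Hence so is $\calL(Y)$, once $\calL(X)$ is given.

\subsection{Prescribing the Bias}

\begin{definition}
A \emph{block} is a possibly empty tuple of nonzero residues whose sum is divisible by $m$ and whose weight is an integer divisible by $m-1$.
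\end{definition}

The spanning statement in the following proof is classical; see for example Milnor \cite{Milnor}.

\begin{lemma}\label{l:bias}
There is an integer $N_0\geq1$ such that, for every odd function $\varphi:\Z/m\Z\to\Z$, the function $N_0\varphi$ is the bias of a block.
\end{lemma}
\begin{proof}
We first show that the functions $t\mapsto\saw{ta/m}$ span the space of odd functions. Let $\varphi$ be an odd real function orthogonal to all of them, and put $\psi(a)=\sum_t\varphi(t)\sin(2\pi at/m)$. The Fourier expansion $\saw{x}=-\sum_{n\geq1}\sin(2\pi nx)/\pi n$ gives
\[
\sum_{n\geq1}\frac{\psi(na)}{n}=0\qquad\text{for all }a\in\Z/m\Z.
\]
Suppose that $\psi\neq0$, and choose $a$ of least additive order $e$ with $\psi(a)\neq0$. The function $n\mapsto\psi(na)$ on $\Z/e\Z$ is odd and supported on the units. So it equals $\sum c_\chi\chi$, a sum over odd Dirichlet characters modulo $e$. Applying the relation to $ua$, with $u$ prime to $e$, we find that $\sum c_\chi L(1,\chi)\chi(u)=0$. Since $L(1,\chi)\neq0$, every $c_\chi$ vanishes, a contradiction. Thus $\psi=0$, and $\varphi=0$ by Fourier inversion.

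The integer combinations of these functions therefore contain a fixed multiple of every odd integer-valued function. Replacing $a$ by $-a$ changes the sign of the function, so the coefficients may be taken non-negative. Such a combination is the bias of a tuple, and any tuple repeated $2m(m-1)$ times is a block.
\end{proof}

\section{Covers of a Fixed Curve}\label{s:fixed}

We keep the notation of \S\ref{s:covers}. The goal of this section is the following result, in which $X$ is arbitrary.

\begin{proposition}\label{p:fixed}
Let $\ba$ be an inertia type. Assume that $g_0=0$, or that every nonzero residue appears at least $4g_0+2$ times in $\ba$. Then $X$ has a $\mu$-ordinary cover of type $\ba$.
\end{proposition}

By openness, it is enough to find such a cover over an algebraically closed extension of $k$.

\subsection{The Gauss--Manin Connection}

Let $K$ be a separable closure of $k(X^r)$, and let $P_1,\dots,P_r\in X(K)$ be the tautological points. Choose a cover $Y\to X_K$ of type $\ba$ branched at these points. Let $H=H^1_{\mathrm{dR}}(Y/K)=\bigoplus H_t$, with Hodge subspaces $\Fil_t\subseteq H_t$. The Gauss--Manin connection $\nabla$ preserves each $H_t$. The cup product is a horizontal perfect pairing between $H_t$ and $H_{-t}$, for which $\Fil_t^\perp=\Fil_{-t}$. We call a $K$-subspace \emph{horizontal} if it is stable under $\nabla$.

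\begin{lemma}\label{l:horizontal}
Let $t\neq0$ and put $\mu_j=\langle ta_j/m\rangle$. Suppose that $g_0=0$, or that $\mu_j(1-\mu_j)$ is a $p$-adic unit for more than $4g_0-4$ indices $j$. Then every horizontal subspace $U\subseteq H_t$ is transverse.
\end{lemma}
\begin{proof}
We begin by computing $\nabla$ on regular forms. Choose a separating element $x\in k(X)$ and put $x_j=x(P_j)\in K$. The $x_j$ form a separating transcendence basis of $K/k$, and $x-x_j$ is a uniformizer at $P_j$. Extend $\partial/\partial x_j$ to the derivation $\partial_j$ of $K(Y)$ that kills $k(X)$, and let $\nabla_j$ be the corresponding operator on $H$.

At a point above $P_l$, the completed local ring is $K[[z]]$ with $z^e=x-x_l$, where $e$ is the ramification index. We have $\partial_jz=0$ if $l\neq j$, and $(\partial_j+d/dx)z=0$ if $l=j$. So $\partial_j$ is regular away from the fiber over $P_j$, and $\partial_j+d/dx$ is regular near that fiber. Let $\omega=\phi\,dx$ be a regular form. By the \v{C}ech description of the connection \cite{KO}, the class $\nabla_j\omega$ is represented by the forms
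\[
\partial_j\phi\,dx\qquad\text{and}\qquad\partial_j\phi\,dx+d\phi
\]
on these two open sets, together with the function $\phi$ on their intersection. This has two consequences.
\begin{enumerate}
\item[(i)] Let $\omega=\phi\,dx\in\Fil_t$ and $\omega'=\phi'dx\in\Fil_{-t}$. Then $\phi\phi'\in K(X)$, and the cup product of $\nabla_j\omega$ with $\omega'$ is $\pm m\,\Res_{P_j}(\phi\phi'dx)$.
\item[(ii)] If $\phi$ is regular above $P_j$, then $\nabla_j\omega$ is the class of the regular form $\partial_j\phi\,dx$.
\end{enumerate}

Now suppose that $U$ is not transverse. Then the spaces
\[
A=U\cap\Fil_t,\qquad A'=(U+\Fil_t)^\perp=U^\perp\cap\Fil_{-t}
\]
are both nonzero. Let $\omega=\phi\,dx\in A$ and $\omega'=\phi'dx\in A'$ be nonzero. Their product is a nonzero rational quadratic differential on $X_K$. It is regular except possibly at the points $P_j$ with $\mu_j\neq0$. At a chosen point above such a $P_j$ we have
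\[
\phi=z^{-e\mu_j}(b_0+b_1z^e+\cdots),\qquad\phi'=z^{-e(1-\mu_j)}(b_0'+b_1'z^e+\cdots),
\]
and therefore
\[
\phi\phi'=\frac{b_0b_0'}{x-x_j}+(b_0b_1'+b_1b_0')+\cdots.
\]
Since $\nabla_j\omega\in U$ and $\omega'\in U^\perp$, statement (i) gives $b_0b_0'=0$. Hence $\omega\omega'$ is regular everywhere. This is impossible if $g_0=0$.

Suppose next that $\mu_j(1-\mu_j)$ is a $p$-adic unit. We have $b_0b_0'=0$ for all $\omega\in A$ and $\omega'\in A'$, so either $b_0$ vanishes identically on $A$ or $b_0'$ vanishes identically on $A'$. Assume the former. Then $\phi$ is regular at the chosen point, and being an eigenfunction it is regular at every point above $P_j$. By (ii), the form $\partial_j\phi\,dx$ lies in $U\cap\Fil_t=A$. Its coefficient of $z^{-e\mu_j}$ is $-(1-\mu_j)b_1$, so $b_1=0$. In the latter case the same argument, applied to the horizontal subspace $U^\perp$, gives $\mu_jb_1'=0$. Either way $\omega\omega'$ vanishes at $P_j$. It thus has more than $4g_0-4$ zeros, a contradiction.
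\end{proof}

\subsection{First Case: \texorpdfstring{$g_0=0$ or $p$ Odd}{g0=0 or p Odd}}

We claim that Lemma \ref{l:horizontal} applies to every $t\neq0$. Only the case $g_0>0$ needs comment. Let $e\geq2$ be the additive order of $t$. Each fraction $i/e$ with $0<i<e$ equals $\mu_j$ for at least $4g_0+2$ indices $j$. If $e\not\equiv1\bmod p$, take $i=1$. Otherwise $e\geq4$, and we take $i=2$. As $p$ is odd, $i(e-i)$ is prime to $p$ in both cases. This proves the claim.

Frobenius and Verschiebung of $J(Y)$ induce horizontal $K$-linear maps
\[
F:H_t^{(p)}\to H_{pt},\qquad V:H_{pt}\to H_t^{(p)},
\]
where $(p)$ denotes pullback along the Frobenius of $K$. For any subspace $U\subseteq H_t$, the pullback $U^{(p)}$ is horizontal, since it is spanned by vectors killed by the connection. If $U$ is transverse, it follows that $U^+$, which is $F(U^{(p)})$ or $V^{-1}(U^{(p)})$, is defined over $K$ and horizontal. By Lemma \ref{l:horizontal} it is again transverse.

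Starting from any transverse subspace of dimension $d$, we may therefore repeat the operation $U\mapsto U^+$ indefinitely. By Lemma \ref{l:plus}, applied over an algebraic closure of $K$, the operator $\Phi_d$ is not nilpotent modulo $p$. Lemma \ref{l:mu} now proves Proposition \ref{p:fixed} in this case.

\subsection{Second Case: \texorpdfstring{$g_0>0$ and $p=2$}{g0>0 and p=2}}

Here $m$ is odd. We first treat one symmetric type, using the canonical theta characteristic \cite{Mumford} in the manner of Raynaud \cite{Raynaud}.

\begin{lemma}\label{l:two}
Let $\bb=(b_j)$ contain each nonzero residue exactly $g_0$ times. If $Y_1\to X$ is a cover of type $\bb$ with general branch points, then $\bigoplus_{t\neq0}M_t$ has only the slopes $0$ and $1$.
\end{lemma}
\begin{proof}
It suffices to show that the Cartier operator is injective on $\bigoplus_{t\neq0}\Fil_t$. This holds if every exact regular form on $Y_1$ is invariant. Let $x\in k(X)$ be separating, and write $\operatorname{div}(dx)=2\Theta$ on $X$. The exact forms on $Y_1$ are the $u^2dx$ with $u\in k(Y_1)$. The functions $u$ for which $u^2dx$ is regular form a Galois-stable vector space, so we need only rule out $u=y^tv$ with $0<t<m$ and $v\in k(X)^\times$.

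Regularity above a point $P$ means that $v_P(u)+\Theta_P>-\frac12$, where the valuation $v_P$ is normalized on $X$. Writing $[\,\cdot\,]$ for the nearest integer, this says that $v$ is a section of $\calO(\Theta+E_t)$, where
\[
E_t=\sum_j[tb_j/m]P_j-tD.
\]
We have $mE_t\sim-\sum d_jP_j$, where $d_j$ is the residue of $tb_j$ of least absolute value. The $d_j$ sum to zero, by the symmetry of $\bb$. The $g_0$ indices with $b_j=1$ share one nonzero value of $d_j$. As the corresponding points vary, the class of $\sum d_jP_j$ therefore sweeps out all of $J(X)$. But the degree zero classes $E$ with $\Theta+E$ effective form a divisor in $J(X)$, and so do their $m$-th multiples. Hence $\Theta+E_t$ is not effective for general branch points.
\end{proof}

We pass to $\ba$ by clutching, as in \cite{Bouw,LMPT}. Remove the entries of $\bb$ from $\ba$ and append $(1,-1)$. By the first case, there is a $\mu$-ordinary cover $Y_2\to\PP^1$ of the resulting type. Let $P\in X$ be a branch point of $Y_1$ with entry $1$. Glue the unique point of $Y_1$ above $P$ to a ramification point of $Y_2$ with entry $-1$. The Galois group acts on the two tangent lines by inverse characters, so we obtain an admissible cover of $X\cup\PP^1$.

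The latter curve is the special fiber of the blow-up of $X\times\operatorname{Spec}k[[\tau]]$ at $(P,0)$, and the other branch points extend to sections. A tame admissible cover deforms along any deformation of its marked base, after a ramified extension of $k[[\tau]]$ (see \cite{ACV,BR}). The geometric generic fiber of the deformation is a cover of $X$ of type $\ba$. The special fiber is of compact type, with Jacobian $J(Y_1)\times J(Y_2)$. By Lemma \ref{l:two} and Remark \ref{r:open}, the graded modules of the nonzero orbits are $\mu$-ordinary on the special fiber, and hence on the generic fiber. This completes the proof of Proposition \ref{p:fixed}.

\section{The Base Curve}\label{s:base}

In this section we realize an arbitrary non-ordinary part, at the cost of a genus that is quadratic in its dimension. We will need the result only for bounded $s$.

\begin{proposition}\label{p:base}
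Let $s\geq2$, and let $\xi$ be a symmetric Newton polygon of height $2s$ or an Ekedahl--Oort type of dimension $s$. Then $\xi\oplus\ord^{g-s}$ occurs for every $g>s(s-1)$.
\end{proposition}

We use three known facts.
\begin{enumerate}
\item[(A)] Every superspecial point of $\calA_s$ lies in the closure of every Newton stratum \cite{OortNP} and of every Ekedahl--Oort stratum \cite{OortEO}.
\item[(B)] Let $\mathcal J$ be a semi-abelian scheme over a power series ring $R$ over $k$, whose generic fiber is a principally polarized abelian variety. Its Raynaud extension $\widetilde{\mathcal J}$ has the same formal completion, and is an extension of a principally polarized abelian scheme $B/R$ by a torus. The finite part of $\mathcal J[p^n]$ is $\widetilde{\mathcal J}[p^n]$. See \cite[II.1--2 and III.7]{FC}.
\item[(C)] The Torelli morphism from the stack of genus two curves of compact type to $\calA_2$ is \'etale. Indeed, by Torelli's theorem it is injective on geometric points and bijective on automorphism groups. It is \'etale at smooth curves, because $\operatorname{Sym}^2H^0(\Omega^1)\cong H^0((\Omega^1)^{\otimes2})$. So it is an open immersion by Zariski's main theorem.
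\end{enumerate}

\begin{proof}[Proof of Proposition \ref{p:base}]
Let $X_0$ be a stable curve whose components are supersingular elliptic curves $E_1,\dots,E_s$, with $g-1$ nodes in all and at least two nodes joining each pair of components. Its arithmetic genus is $g$. Let $R$ be its universal deformation ring over $k$. This is a power series ring, and its variables may be chosen to include a smoothing parameter $\tau_\alpha$ for each node $\alpha$.

Apply (B) to the relative $\operatorname{Pic}^0$ of the universal curve. The abelian scheme $B$ has special fiber $B_0=\prod E_i$. It defines a map $R'\to R$, where $R'$ is the deformation ring of the principally polarized variety $B_0$. The ring $R'$ is a power series ring in $s(s+1)/2$ variables. Its tangent space is contained in the space of all first-order deformations of $B_0$, which we view as the space of $s\times s$ matrices
\[
\bigoplus_{i,j}\operatorname{Hom}\bigl(H^0(E_i,\Omega^1),H^1(E_j,\calO)\bigr).
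\]

Let $\alpha$ be a node joining $E_i$ and $E_j$, and let $Z$ be the genus two curve obtained by joining them at $\alpha$ alone. Take any first-order deformation of $Z$, deform the other $E_l$ trivially, and glue along lifts of the remaining marked points. This gives a first-order deformation of $X_0$ on which $\tau_{\alpha'}=0$ for all $\alpha'\neq\alpha$. The corresponding deformation of $B_0$ is the product of the deformed Jacobian of $Z$ with the other $E_l$. By (C), we obtain in this way every symmetric matrix supported in the rows and columns $i,j$. As the pair varies, these matrices span a space of dimension $s(s+1)/2$.

Thus $\operatorname{Spec}R\to\operatorname{Spec}R'$ is surjective on tangent spaces. Since each pair of components is joined by at least two nodes, it remains surjective on each hyperplane $d\tau_\alpha=0$. Hence, for each $\alpha$, we can write $R$ as a power series ring over $R'$ with $\tau_\alpha$ among the variables.

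By (A), there is a prime $\pp\subset R'$ at which the universal abelian variety has invariant $\xi$. The ideal $\pp R$ is prime, lies over $\pp$, and contains no $\tau_\alpha$. So the geometric fiber $X$ of the universal curve at $\pp R$ is smooth. At this point, $\widetilde{\mathcal J}[p^\infty]$ is a $p$-divisible subgroup of $J(X)[p^\infty]$ of the same dimension $g$, and so the quotient is \'etale. It follows that $\calL(X)$ is the local-local part of the fiber of $B[p^\infty]$. Therefore $X$ has invariant $\xi\oplus\ord^{g-s}$. The locus of such curves in $\calM_g$ is locally closed and non-empty, so it has a $k$-point.
\end{proof}

\section{Assembling Covers and Main Results}

We now combine the last three sections. We also prove the obstruction needed for Theorem \ref{t:EO}.

\subsection{Covers of Prescribed Genus}

\begin{lemma}\label{l:genus}
Let $m\geq3$ be prime to $p$. There is a constant $C_m$ with the following property. Let $X$ be a curve of genus $g_0$, let $\bb$ be a block, and suppose that
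\[
g\geq\gamma(\bb)+C_m(g_0+1),\qquad g\equiv g_0\pmod{m-1}.
\]
Then $X$ has $\mu$-ordinary covers of degree $m$, genus $g$ and bias $\beta_\bb$. They form a locus of dimension at least $g/m$ in $\calM_g$.
\end{lemma}
\begin{proof}
Let $\mathbf u$ contain each nonzero residue $2(m-1)$ times. Both $\mathbf u$ and $(1,-1)$ are blocks of bias zero, and the latter has weight $m-1$. Put $C_m=m+2\gamma(\mathbf u)$. Let $\ba$ consist of $\bb$, of $2g_0+1$ copies of $\mathbf u$, and of $n\geq0$ copies of $(1,-1)$. By \eqref{eq:genus}, a cover of type $\ba$ has genus
\[
m(g_0-1)+1+\gamma(\bb)+(2g_0+1)\gamma(\mathbf u)+n(m-1).
\]
For $n=0$ this is at most $g$ and congruent to $g_0$ modulo $m-1$. So it equals $g$ for a suitable $n$.

By Proposition \ref{p:fixed}, the $\mu$-ordinary covers form a non-empty open subset of $\calH(X,\ba)$. Its dimension is the length $r$ of $\ba$. Its map to $\calM_g$ has fibers of dimension at most $3$, because $\operatorname{Aut}(Y)$ is finite and $\dim\operatorname{Aut}(X)\leq3$. Finally, $r\geq2g_0+6$ by construction, and $r\geq2\gamma(\ba)/m\geq2g/m-2g_0$ by \eqref{eq:genus}. Averaging these two bounds gives $r-3\geq g/m$.
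\end{proof}

\subsection{A Lower Bound for the \texorpdfstring{$p$}{p}-Rank}

\begin{lemma}\label{l:lower}
Let $Y$ be a curve of genus $g$ with Cartier operator $\mathcal C$. If $\mathcal C^h$ has rank $f$ on $H^0(Y,\Omega^1)$, then $g<p^{2h}(f+1)$.
\end{lemma}
\begin{proof}
Put $q=p^h$. By duality, $F^h$ has rank $f$ on $H^1(Y,\calO)$. Choose $f+1$ distinct points with uniformizers $z_i$. The class of some nonzero polar part $\sum c_i/z_i$ is killed by $F^h$, so $\sum c_i^q/z_i^q$ is the polar part of a rational function. After extracting $p$-th roots as often as possible, we obtain a separating function $x$ of degree at most $q(f+1)$.

Let $U$ be the space of regular forms vanishing on $q-1$ times the polar divisor of $x$. Then $\dim U\geq g-(q-1)q(f+1)$. The semilinear map
\[
\omega\mapsto\bigl(\mathcal C^h(x^i\omega)\bigr)_{0\leq i<q}
\]
sends $U$ into a space of dimension $qf$. The $x^i$ form a basis of $k(Y)$ over $k(Y)^q$. A nonzero $\omega$ in the kernel would therefore make $\mathcal C^h$ vanish on all rational forms, whereas it fixes $dx/x$. So the map is injective, and $g\leq qf+(q-1)q(f+1)<q^2(f+1)$.
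\end{proof}

\subsection{Main results}

The following theorem underlies Theorems \ref{t:NP} and \ref{t:EO}. The device of writing words along Frobenius orbits modulo $p^L-1$ is also used by Pries and Ulmer \cite{PU}.

\begin{theorem}\label{t:main}
There are integers $m\geq3$, $N\geq1$ and $C\geq1$, depending only on $p$ and $h$, with the following property. Let $X$ be any curve, of genus $g_0$, and let $\nu:\calW_h\to\Z_{\geq0}$ be symmetric. If
\[
g\geq C\bigl(g_0+s(\nu)+1\bigr),\qquad g\equiv g_0\pmod{m-1},
\]
then there is a cyclic cover $Y\to X$ of degree $m$ and genus $g$ with
\[
\calL(Y)\cong\calL(X)\times\calG(\nu)^N.
\]
These curves form a locus of dimension at least $g/m$ in $\calM_g$.
\end{theorem}
\begin{proof}
Let $L$ be a multiple of $h!$ and put $m=p^L-1$. Call an orbit $O$ of multiplication by $p$ on $\Z/m\Z$ \emph{good} if it has length $L$ and $O\neq-O$. An element of any other orbit is killed by $2$, by $p^{L/2}+1$, or by $p^d-1$ for some $1\leq d\leq L/2$. There are at most $3p^{L/2}+3$ such elements, so the number of good orbits tends to infinity with $L$.

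Let $\calW'$ be a set of representatives for $\calW_h$ modulo complement. Fix $L$ so large that we can assign to each $w\in\calW'$ a good orbit $O_w$, with all the $\pm O_w$ distinct. Choose $t_w\in O_w$ and extend $w$ periodically to $\Z/L\Z$. Define an odd function by
\[
\varphi_w(\pm p^it_w)=\pm w_i,\qquad\varphi_w=0\text{ outside }\pm O_w.
\]
By Lemma \ref{l:bias} there is a block $\bb_w$ with bias $N_0\varphi_w$. Let $\bb$ consist of $d_w$ copies of each $\bb_w$, where
\[
d_w=\begin{cases}2\ell(w)\nu(w)&\text{if }w\neq w^c,\\ \ell(w)\nu(w)&\text{if }w=w^c.\end{cases}
\]
The weight of $\bb$ is at most a constant times $s(\nu)$. For a suitable $C$, Lemma \ref{l:genus} therefore provides $\mu$-ordinary covers $Y\to X$ of genus $g$ and bias $\sum d_wN_0\varphi_w$, forming a locus of the required dimension.

We read off $\calL(Y)$ from \eqref{eq:sig}. On $O_w$ the signature is a constant plus $d_wN_0w_i$. The non-constant words of this orbit are thus $d_wN_0$ copies of the $L/\ell(w)$-fold repetition of $w$. On $-O_w$ the signature is a constant plus $d_wN_0w_i^c$, and we get the same with $w^c$ in place of $w$. On every other nonzero orbit the signature is constant, so only constant words appear. By Lemma \ref{l:word},
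\[
\calL(Y)\cong\calL(X)\times\prod_{w\in\calW'}\bigl(\calG(w)\times\calG(w^c)\bigr)^{d_wN_0L/\ell(w)}=\calL(X)\times\calG(\nu)^{2N_0L}.
\]
We take $N=2N_0L$.
\end{proof}

\begin{corollary}
Theorems \ref{t:NP} and \ref{t:EO} hold.
\end{corollary}
\begin{proof}
We prove the two existence statements together. Let $s=g-f$. The general curve is ordinary, so we may assume that $s\geq1$. The non-ordinary part of the given polygon or type is that of $\calG(\nu)$, for a symmetric $\nu$ with $s(\nu)=s$. Let $m$, $N$ and $C$ be as in Theorem \ref{t:main}, and write
\[
\nu=N\nu_1+\nu_0,\qquad0\leq\nu_0<N.
\]
Both $\nu_0$ and $\nu_1$ are symmetric, and there are finitely many possibilities for $\nu_0$.

Apply Proposition \ref{p:base} to the invariant of $\calG(\nu_0)$, adding ordinary factors first if $s(\nu_0)<2$. We obtain a curve $X$ such that $\calL(X)$ has the same invariant as $\calG(\nu_0)$, of genus
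\[
g_0\equiv g\pmod{m-1},\qquad g_0\leq C',
\]
where $C'$ depends only on $p$ and $h$. Let $\varepsilon$ be the smaller of $1/m$ and $1/(C(C'+2))$. If $s\leq\varepsilon g$, then
\[
g\geq C(C'+2)s\geq C\bigl(g_0+s(\nu_1)+1\bigr).
\]
Theorem \ref{t:main} gives curves $Y$ of genus $g$ with $\calL(Y)\cong\calL(X)\times\calG(N\nu_1)$, forming a locus of dimension at least $\varepsilon g$. They have the prescribed invariant.

For part (2) of Theorem \ref{t:EO}, note that $V^h$ kills $M(w)/pM(w)$ for every $w\in\calW_h$. If a curve has type $G$, then $\mathcal C^h$ has rank $f$, and Lemma \ref{l:lower} gives $f+1>p^{-2h}g$.
\end{proof}

\begin{corollary}
Theorem \ref{t:half} holds.
\end{corollary}
\begin{proof}
Take $m=p+1$, so that the orbits are the sets $\{t,-t\}$. The tuple consisting of $m$ ones is a block of weight $p(p+1)/2$. Its bias is $t-m/2$ for $0<t<m$. In a $\mu$-ordinary cover whose bias is $n$ times this, the only non-constant word is $10$. It appears with multiplicity
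\[
n\sum_{0<t<m/2}(m-2t)=n\,\frac{p^2-1}{4},
\]
and $\calG(10)\cong E[p^\infty]$.

Write $s=n(p^2-1)/4+s_0$ with $0\leq s_0<(p^2-1)/4$. By Proposition \ref{p:base} there is a curve $X$ with $\calL(X)[p]\cong E[p]^{s_0}$, whose genus $g_0$ is congruent to $g$ modulo $p$ and bounded in terms of $p$. The weight of $n$ copies of our block is at most $2ps/(p-1)$. So Lemma \ref{l:genus} applies whenever
\[
g\geq\frac{2p}{p-1}\,s+C_m(g_0+1),
\]
and it gives a curve $Y$ of genus $g$ with $\calL(Y)[p]\cong E[p]^s$. The Dieudonn\'e module $M$ of $\calL(Y)$ then satisfies $FM=VM$. Hence $F^2M=pM$, and all of its slopes are $\frac12$.
\end{proof}

\section{Glossary of notation}

\begin{description}
\item[$\calL(Y)$] The local-local part of $J(Y)[p^\infty]$.
\item[$\calW_h$] The non-constant primitive words of length at most $h$.
\item[$M(w)$, $\calG(w)$] The Dieudonn\'e module and the $p$-divisible group of a word.
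\item[$\calG(\nu)$, $s(\nu)$] The product of the $\calG(w)^{\nu(w)}$, and half of its height.
\item[$\Fil_i$, $\ff_i$] The Hodge subspace of a graded piece, and its dimension.
\item[$\Phi_d$] The normalized $d$-th exterior power of Frobenius around an orbit.
\item[$X$, $g_0$, $m$] The base curve, its genus, and the degree of the cover.
\item[$\gamma(\ba)$, $\beta_\ba$] The weight and the bias of a tuple (\S\ref{ss:defs}).
\item[$\calH(X,\ba)$] The parameter space of covers of $X$ of type $\ba$.
\end{description}

\begin{thebibliography}{99}

\bibitem{ACV} D. Abramovich, A. Corti, and A. Vistoli. Twisted bundles and admissible covers. \emph{Comm. Algebra}, 31:3547--3618, 2003.

\bibitem{BR} J. Bertin and M. Romagny. Champs de Hurwitz. \emph{M\'em. Soc. Math. Fr.}, 125--126, 2011.

\bibitem{Blache} R. Blache. Generic ordinarity for abelian coverings of the projective line. arXiv:2607.21033, 2026.

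\bibitem{BP} J. Booher and R. Pries. Realizing Artin--Schreier covers of curves with minimal Newton polygons in positive characteristic. \emph{J. Number Theory}, 214:240--250, 2020.

\bibitem{Bouw} I. Bouw. The $p$-rank of ramified covers of curves. \emph{Compositio Math.}, 126:295--322, 2001.

\bibitem{Ekedahl} T. Ekedahl. On supersingular curves and abelian varieties. \emph{Math. Scand.}, 60:151--178, 1987.

\bibitem{FvdG} C. Faber and G. van der Geer. Complete subvarieties of moduli spaces and the Prym map. \emph{J. Reine Angew. Math.}, 573:117--137, 2004.

\bibitem{FC} G. Faltings and C.-L. Chai. \emph{Degeneration of Abelian Varieties}. Springer, 1990.

\bibitem{vdGvdV} G. van der Geer and M. van der Vlugt. On the existence of supersingular curves of given genus. \emph{J. Reine Angew. Math.}, 458:53--61, 1995.

\bibitem{Katz} N. Katz. Slope filtration of $F$-crystals. \emph{Ast\'erisque}, 63:113--163, 1979.

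\bibitem{KO} N. Katz and T. Oda. On the differentiation of de Rham cohomology classes with respect to parameters. \emph{J. Math. Kyoto Univ.}, 8:199--213, 1968.

\bibitem{KM} J. Kramer-Miller. Some unlikely intersections between the Torelli locus and Newton strata in $\calA_g$. arXiv:2006.04927, 2020.

\bibitem{LMPT} W. Li, E. Mantovan, R. Pries, and Y. Tang. Newton polygon stratification of the Torelli locus in unitary Shimura varieties. \emph{Int. Math. Res. Not.}, 2022. arXiv:1811.00604.

\bibitem{LMS} Y. Lin, E. Mantovan, and D. Singal. Abelian covers of $\PP^1$ of $p$-ordinary Ekedahl--Oort type. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{Milnor} J. Milnor. On polylogarithms, Hurwitz zeta functions, and the Kubert identities. \emph{Enseign. Math.}, 29:281--322, 1983.

\bibitem{Moonen} B. Moonen. Serre--Tate theory for moduli spaces of PEL type. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 37:223--269, 2004.

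\bibitem{Mumford} D. Mumford. Theta characteristics of an algebraic curve. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 4:181--192, 1971.

\bibitem{Oda} T. Oda. The first de Rham cohomology group and Dieudonn\'e modules. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 2:63--135, 1969.

\bibitem{OortEO} F. Oort. A stratification of a moduli space of abelian varieties. In \emph{Moduli of Abelian Varieties}, Progr. Math. 195, pages 345--416. Birkh\"auser, 2001.

\bibitem{OortNP} F. Oort. Newton polygon strata in the moduli space of abelian varieties. In \emph{Moduli of Abelian Varieties}, Progr. Math. 195, pages 417--440. Birkh\"auser, 2001.

\bibitem{Oort05} F. Oort. Abelian varieties isogenous to a Jacobian. In Problems from the Workshop on Automorphisms of Curves. \emph{Rend. Sem. Mat. Univ. Padova}, 113:129--177, 2005.

\bibitem{PriesSurvey} R. Pries. Current results on Newton polygons of curves. arXiv:1806.04654, 2018.

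\bibitem{PriesOort} R. Pries. Some cases of Oort's conjecture about Newton polygons. arXiv:2306.11080, 2023.

\bibitem{PU} R. Pries and D. Ulmer. Every $BT_1$ group scheme appears in a Jacobian. arXiv:2101.07946, 2021.

\bibitem{Raynaud} M. Raynaud. Sections des fibr\'es vectoriels sur une courbe. \emph{Bull. Soc. Math. France}, 110:103--125, 1982.

\bibitem{Re} R. Re. The rank of the Cartier operator and linear systems on curves. \emph{J. Algebra}, 236:80--92, 2001.

\end{thebibliography}

\end{document}
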